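\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\df}{\stackrel{\rm def}{=}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\br}[1]{\left\langle #1\right\rangle}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fM}{\mathfrak M}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}{Problem}

\title{On the Values of the Permanent of $(\pm1)$-Matrices\\ and Kr\"auter's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For all sufficiently large $n$, we show that an integer of absolute value at most $n!\exp(-n^{4/5})$ is the permanent of an $n\times n$ matrix with $\pm1$ entries if and only if it satisfies the classical 2-adic condition. In particular, Kr\"auter's conjecture on the minimum positive permanent holds for all sufficiently large $n$.
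\end{abstract}

\section{Introduction}
Which integers occur as the \textbf{permanent}
\[
\per(A)\df\sum_{\sigma\in S_n}\prod_{i=1}^n a_{i\sigma(i)}
\]
of an $n\times n$ matrix with $\pm1$ entries? One restriction has been known for a long time. Put $t=\lfloor\log_2(n+1)\rfloor$. Sharpening a result of Wang \cite{Wang}, Kr\"auter and Seifter \cite{KS} proved that $\per(A)$ is divisible by $2^{n-t}$, and that the quotient is odd when $n=2^t-1$. Kr\"auter conjectured that $2^{n-t}$ is itself attained, and so is the minimum positive value.\footnote{A different conjecture of Kr\"auter, an upper bound on the permanent in terms of the rank, was proved in \cite{BG}.} The conjecture appears in Minc's list of open problems \cite{Minc}. Wanless \cite{Wanless} verified it for $n\le20$, and showed that $0$ is attained whenever $n\ne2^t-1$.

Recent work has concerned the size of the range. Ingram and Razborov \cite{IR} proved that it is superpolynomial. They also asked about its structure, in particular about the progressions it contains, and posed Kr\"auter's conjecture as their Problem 3. Hunter, Kwan and Sauermann \cite{HKS} then deduced an exponential lower bound from an anticoncentration theorem. Neither argument produces a \emph{prescribed} value. A typical permanent has size $n^{n/2+o(n)}$ \cite{TV}, so prescribing one means controlling on the order of $n\log n$ bits, while a row of the matrix has only $n$.

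\medskip
Our main result (Theorem \ref{thm:main}) says that, up to a height of $(n!)^{1-o(1)}$, the restriction of Kr\"auter and Seifter is the only one. This settles Kr\"auter's conjecture for all large $n$.

As in \cite{IR}, we exploit the linearity of the permanent in a single line. We combine it with gadgets for the matching polynomial, two counting arguments and the circle method. Our basic four-vertex gadget has the shape of the Cai--F\"urer--Immerman gadget \cite{CFI}; see \cite{DW} for a use of such gadgets with matchings, and \cite{CX} for linear combinations of matching gadgets. The proof is self-contained.

\section{Notation and the main results}
\begin{itemize}
\item $\Omega_n$ - the set of all $n\times n$ matrices with $\pm1$ entries
\item $t\df\lfloor\log_2(n+1)\rfloor$ and $M\df2^{t-n}n!$
\item $v_2$ - the 2-adic valuation
\item $\|\theta\|$ - the distance from $\theta$ to $\mathbb Z$, and $e(\theta)\df e^{2\pi i\theta}$
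\item $\rho_G(x)\df\sum_j m_jx^j$ - the matching polynomial of a graph $G$, where $m_j$ counts matchings with $j$ edges (if edges have weights, a matching is counted with the product of its weights)
\end{itemize}
All graphs are bipartite, and we call the vertices on the two sides \textbf{rows} and \textbf{columns}. An integer $T$ is \textbf{admissible} if $n\neq2^t-1$ or $T$ is odd.

\begin{theorem}\label{thm:main}
Let $n$ be sufficiently large and let $|X|\le n!\exp(-n^{4/5})$. Then $X=\per(A)$ for some $A\in\Omega_n$ if and only if $X=2^{n-t}T$ for an admissible integer $T$.
\end{theorem}

In particular, the range contains an arithmetic progression of length $(n!)^{1-o(1)}$. Taking $T=1$ gives Kr\"auter's conjecture for large $n$.

\begin{theorem}\label{thm:krauter}
For all sufficiently large $n$, the minimum positive value of the permanent on $\Omega_n$ is $2^{n-\lfloor\log_2(n+1)\rfloor}$.
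\end{theorem}

We have not computed the threshold. It is far larger than $20$, so finitely many cases of the conjecture remain open.

\section{Preliminaries}
\subsection{Permanents and matchings}
Let $G$ have $n$ rows and at most $n$ columns. Let $A_G\in\Omega_n$ have $-1$ exactly at the edges of $G$, with any missing columns filled with ones. Writing $-1=1-2$ and expanding gives the standard formula $\per(A_G)=\sum_j(-2)^jm_j(n-j)!$. Define
\[
L(f)\df2^{t+1}\int_0^\infty f(s)e^{-2s}\,ds,\qquad \val(\Phi)\df L\big(s^n\Phi(-1/s)\big)\quad(\deg\Phi\le n).
\]
Since $L(s^j)=2^{t-j}j!$, we get
\[
\per(A_G)=2^{n-t}\val(\rho_G),\qquad|\val(\rho_G)|\le M.
\]
Integration by parts gives
\begin{equation}\label{eq:parts}
L(f-f'/2)=2^tf(0).
\end{equation}

\begin{lemma}\label{lem:adic}
Let $f\in\mathbb Z[s]$. If $\deg f\le n$, then $L(f)\in\mathbb Z$. If $\deg f<2^{a+1}-1$ and $f\bmod2$ has degree $2^a-1$, then $v_2(L(f))=t-a$.
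\end{lemma}
\begin{proof}
By Legendre's formula, $t-v_2(L(s^j))$ is the binary digit sum of $j$. This sum is at most $a$ for $j<2^{a+1}-1$, less than $a$ for $j<2^a-1$, and equal to $a$ for $j=2^a-1$. Finally, $n<2^{t+1}-1$.
\end{proof}

This recovers the ``only if'' part of Theorem \ref{thm:main}. For estimates we use the recurrence (see \cite{HL})
\begin{equation}\label{eq:rec}
\rho_G=\rho_{G-v}+x\sum_{u\sim v}w_{uv}\,\rho_{G-v-u},
\end{equation}
where $w_{uv}$ are the edge weights.

\begin{lemma}\label{lem:size}
Let $G$ have $E$ edges, weights in $[0,1]$ and maximum degree at most $S/8$.
\begin{enumerate}
\item[(a)] If $s\ge S$ and $x=-1/s$, then $\rho_G>0$ and $1\le\rho_{G-v}/\rho_G\le1+4\deg(v)/s$ for every $v$. Hence $e^{-4E/s}\le\rho_G\le1$.
\item[(b)] If $\deg\rho_G\le m$ and $0<s\le S$, then $|s^m\rho_G(-1/s)|\le S^me^{E/S}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By induction, $0<\rho_{G-v-u}\le2\rho_{G-v}$. So \eqref{eq:rec} gives $1-2\deg(v)/s\le\rho_G/\rho_{G-v}\le1$. Deleting the rows one at a time completes (a). Part (b) follows from $m_j\le E^j/j!$.
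\end{proof}

\subsection{Signals}
To \textbf{pad} a vertex is to give it a new neighbour of degree one. These neighbours count as rows or columns, but are otherwise left implicit. Put $\mu_v=1+x$ if $v$ is padded and $\mu_v=1$ otherwise.

Take commuting variables $\partial_v$ with $\partial_v^2=0$, and set $\partial_v=0$ if $v$ is not in the graph at hand. Define $\br{\prod_{v\in S}\partial_v}_G\df\rho_{G-S}$ and extend linearly over $\mathbb Q[x]$. With $N_v\df\sum_{u\sim v}w_{uv}\partial_u$, recurrence \eqref{eq:rec} reads
\begin{equation}\label{eq:rec2}
\br\Phi_G=\br{(\mu_v+xN_v)\Phi}_{G-v}\qquad\text{if $\Phi$ does not contain }\partial_v.
\end{equation}

A \textbf{form} is a combination, with coefficients $0,\pm1$, of variables on one side. To \textbf{attach} two forms on opposite sides is to join every vertex with coefficient $+1$ in one to every vertex with coefficient $+1$ in the other, and likewise for $-1$.

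A \textbf{pair} $R=(a,b)$ consists of two vertices on one side, both padded or both unpadded. Its form is $\Delta(R)\df\partial_a-\partial_b$, and attaching $R$ means attaching this form.

A \textbf{cell} consists of four vertices $c_{\epsilon\eta}$ $(\epsilon,\eta=\pm1)$ on one side, all padded or all unpadded. Its three \textbf{ports} are the forms $\sum\epsilon\,\partial_{c_{\epsilon\eta}}$, $\sum\eta\,\partial_{c_{\epsilon\eta}}$ and $\sum\epsilon\eta\,\partial_{c_{\epsilon\eta}}$. They are attached to forms with disjoint supports. Any other neighbour of a cell is common to all four vertices.

\begin{lemma}\label{lem:rules}
Suppose $\Phi$ does not involve the pair or cell in question.
\begin{enumerate}
\item[(a)] (Pair rule.) $\br{\Delta(R)\Phi}_G=-x\br{(N_a-N_b)\Phi}_{G-R}$.
\item[(b)] (Cell rule.) Let the port $\chi$ be attached to nothing, and the other two ports to $\alpha$ and $\beta$. Then $\br{\chi\Phi}_G=2x^2\br{\alpha\beta\Phi}_{G'}$. Here $G'$ has the cell replaced by one vertex, its \textbf{centre}. The centre is padded if the cell was, is joined to the common neighbours, and is joined with weight $1/2$ to the supports of $\alpha$ and $\beta$.
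\item[(c)] In (b), if $G$ is unweighted and $\Phi$ has integer coefficients, then $\br{\chi\Phi}_G\in2\mathbb Z[x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows by applying \eqref{eq:rec2} to $b$ in $G-a$ and to $a$ in $G-b$.

For (b), relabel so that $\chi$ is the port $\epsilon\eta$. Write $P$ for $\mu+xN$ at the centre. At $c_{\epsilon\eta}$ this expression is $P_{\epsilon\eta}=P+x(\epsilon\alpha+\eta\beta)/2$. Now use \eqref{eq:rec2} and
\[
(P_{++}+P_{--})P_{+-}P_{-+}-(P_{+-}+P_{-+})P_{++}P_{--}=2x^2\alpha\beta P.
\]

For (c), we have $2P\equiv x(\alpha+\beta)\pmod 2$, and the square of a form is even.
\end{proof}

We call a form occurring as a factor inside a bracket a \textbf{signal}, and think of these rules as moving it through the graph. A signal \textbf{dies} if the bracket is zero. Both rules delete as many further rows, and as many further columns, as they add powers of $x$.

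\subsection{Gadgets}\label{sec:gadgets}
\paragraph{Paths.} Let $p_a$ be the matching polynomial of the path on $a$ vertices, and let $U_e(s)\df s^ep_{2e+1}(-1/s)$. Then $U_0=1$, $U_1=s-2$ and $U_{e+1}=(s-2)U_e-U_{e-1}$. Thus the $U_e$ are monic and form a basis of $\mathbb Z[s]$, in which $s^e$ has coefficients at most $4^e$.

Induction on $a$ gives $p_ap_b-p_{a-1}p_{b+1}=(-x)^ap_{b-a}$ for $1\le a\le b$. In a path with $m$ rows and $m$ columns, every unordered split $a+b=2m-1$ arises from deleting a column. Take $a=m-1-e$, where $0\le e\le m-2$. We obtain a form $\pi_e$ on two columns within distance $e+2$ of the middle, with
\begin{equation}\label{eq:path}
\br{\pi_e}=(-x)^{m-1}U_e(-1/x).
\end{equation}

\paragraph{Links.} A \textbf{link of multiplicity $N$} between row pairs $R,R'$ consists of $N$ column pairs, each attached to both. By the pair rule, the signal $\Delta(R)$ crosses the link and becomes $Nx^2\Delta(R')$, while $R$ and one column pair are deleted. A signal that returns from $R'$ to one of the other column pairs dies.

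\paragraph{Chains.} The \textbf{chain} for row forms $\alpha_1,\dots,\alpha_r$ consists of new row pairs $R_1,\dots,R_r$, column cells $C_1,\dots,C_r$ and a terminal row $y$. The ports of $C_i$ are attached to $\Delta(R_i)$, $\alpha_i$ and $\Delta(R_{i+1})$, where $\Delta(R_{r+1})$ means $\partial_y$. We use two consequences of Lemma \ref{lem:rules}.

\emph{Forward.} The signal $\Delta(R_i)$ becomes
\begin{equation}\label{eq:chain}
\pm(2x^3)^{r-i+1}\alpha_i\cdots\alpha_r\,\partial_y,
\end{equation}
with $R_i,\dots,R_r$ deleted and $C_i,\dots,C_r$ replaced by their centres. This holds provided that the signals branching off at $R_i,\dots,R_r$, into $C_{i-1}$ or into anything else attached there, all die. A centre causes no branching, since it is joined equally to both rows of a pair.

\emph{Backward.} Suppose the support of $\alpha_i$ has been deleted, and a signal enters $C_i$ through the corresponding port. The cell rule produces the factor $\Delta(R_i)$. If nothing else is attached to $R_2,\dots,R_r$, this factor travels back through $C_{i-1},\dots,C_1$ to $R_1$. So the signal dies if the signal leaving the chain at $R_1$ dies, or if $\alpha_1=0$ and $i\geq 2$. We call such a chain \textbf{idle}.

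\paragraph{Registers.} A \textbf{register} consists of row pairs $(a_i,b_i)$, $0\le i\le r$, and rows $y_1,\dots,y_r$. Write $\Delta_i=\partial_{a_i}-\partial_{b_i}$ and $\sigma_i=\partial_{a_i}+\partial_{b_i}$. The \textbf{forms of the register} are
\[
\sigma_{i-1}+\sigma_i,\qquad\sigma_{i-1}+\sigma_i+\partial_{y_i},\qquad\sigma_{i-1}+\partial_{y_i}\qquad(1\le i\le r).
\]
Let $\Pi$ be their product, and let $\Pi_i$ be the product of $\partial_v$ over all rows of the register outside pair $i$. For an integer $z=\sum_{i\le r}z_i2^i$ with $z_i\in\{0,1\}$, put $\zeta(z)\df\sum z_i\Delta_i$.

\begin{lemma}\label{lem:reg}
If pair $i$ has been deleted, then $\Pi=2^{r+i}\Pi_i$. In general, $\Delta_i\Pi=2^{r+i}\Delta_i\Pi_i$, and $\zeta(z)^2\Pi$ is $-2^{r+1}z$ times the product of all variables of the register.
\end{lemma}
\begin{proof}
With $\sigma_i=0$, the product $\Pi$ has degree $3r$ in $3r$ variables, so it is a multiple of $\Pi_i$. The coefficient of $\prod_l\partial_{y_l}$ in it is $\prod_l(\sigma_{l-1}+\sigma_l)(2\sigma_{l-1}+\sigma_l)$. Work outwards from $i$, using $\sigma_l^3=0$. The $l$th factor must contribute $2\sigma_{l-1}^2$ if $l\le i$, and $\sigma_l^2$ if $l>i$. As $\sigma_l^2=2\partial_{a_l}\partial_{b_l}$, the first claim follows. The others follow from $\Delta_i\sigma_i=0$, $\Delta_i^2=-2\partial_{a_i}\partial_{b_i}$, and $\Delta_l\Pi_i=0$ for $l\ne i$.
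\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Let $n$ be large, and set
\begin{gather*}
D=\lceil n^{0.16}\rceil,\qquad k=\lceil n^{0.85}\rceil,\qquad\Gamma=2\lceil n^{0.86}\rceil,\qquad W=\lceil n^{0.88}\rceil,\\
B=\lceil n^{0.91}\rceil,\qquad K=\Gamma\lceil n^{0.06}\rceil.
\end{gather*}
Let $h$ be the power of two in $[n^{0.885},2n^{0.885})$.

Our graph $G$ is the disjoint union of a graph $Q$ and two graphs $H',H''$, together with one more column $\kappa$. The gadgets make certain \emph{differences} of permanents depend linearly on digits that we choose. The permanent itself also contains terms that depend on these digits in a way we cannot compute. In $H'$ and $H''$ we make those terms constant by pigeonholing. In $Q$ we take a union bound over all their possible values. What remains is a bilinear expression, to which the circle method applies.

\subsection{The graphs $H'$ and $H''$}
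Both are instances of the following graph $H$. Take a register with $k$ pairs, a second register with $D$ pairs, and a path with $D+1$ rows and $D+1$ columns. Pair $j$ of the second register is attached to $\pi_j$. Add the chain for the forms of both registers, and let $R$ be its first pair.

Put $d=\lceil k\log^2n/D\rceil$. For $1\le r\le d$ and $0\le j<D$, choose a digit $0\le z_{rj}<2^k$. Add the chain for
\[
\zeta(z_{rj}),\ \zeta(z_{rj}),\ \Delta_j,\ \Delta(R),
\]
where $\zeta$ refers to the first register and $\Delta_j$ to the second. We call these $dD$ chains \textbf{selectors}. Finally, pad all vertices outside the path.

Start a signal at the first pair of selector $(r,j)$. All other selectors are idle, as nothing is attached to their first pairs. Apply \eqref{eq:chain} to the selector and then to the long chain. Then apply Lemma \ref{lem:reg}, the pair rule at pair $j$, and \eqref{eq:path}. This shows that $x$ times the bracket equals $\Psi(2^jz_{rj}U_j)$, where
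\[
\Psi(Y)\df\pm2^{c_H}x^{d_H}\rho_{H^\circ}(x)\,Y(-1/x).
\]
Here $k\le c_H=O(k)$, $d_H=O(k)$, and $H^\circ$ is what is left of $H$ outside the path. Both registers have been deleted. So $H^\circ$ (up to isomorphism), the exponents and the sign depend neither on the digits nor on $(r,j)$.

\begin{lemma}\label{lem:H}
There are polynomials $q,q_1$ and a set
\[
\cY\subseteq\Big\{\sum_{j<D}2^jz_jU_j:\ 0\le z_j<2^k\Big\},\qquad|\cY|\ge M^2,
\]
with the following property. For every $Y\in\cY$ there are digits, and a set $S$ of $dD$ rows of $H$, such that $\rho_H=q$ and $x\sum_{v\in S}\rho_{H-v}=q_1+\Psi(Y)$.
\end{lemma}
\begin{proof}
Let $S_0$ consist of the second row of the first pair of each selector. Put $q=\rho_H$ and $q_1=x\sum_{v\in S_0}\rho_{H-v}$.

The selectors are pairwise non-adjacent copies of one graph of bounded size, with matching polynomial $\rho_0$, say. Only $b=O(k)$ vertices lie outside them, so the edges of a matching join at most $b$ selectors to the outside. Hence each of $q,q_1$ is $\rho_0^{dD-b-1}$ times an integer polynomial of degree $O(k)$ with coefficients $n^{O(k)}$. There are thus $n^{O(k^2)}$ possibilities for $(q,q_1)$. As $kdD\ge k^2\log^2n$, one of them arises from at least $2^{kdD/2}$ choices of digits. Fix it.

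Such a choice is determined by the polynomials $Y_r=\sum_j2^jz_{rj}U_j$, $r\le d$. Let $\cY$ be the set of all $Y_r$ that occur. Then $|\cY|^d\ge2^{kdD/2}$, so $|\cY|\ge2^{kD/2}\ge M^2$. To realize $Y_r$, replace the second row by the first in $S_0$ for the selectors $(r,j)$, $j<D$.
\end{proof}

\subsection{The graph $Q$}
It has the following parts. Vertices are unpadded unless we say otherwise.

\paragraph{The ladder.} Take pairs $\Lambda_1,\dots,\Lambda_\ell$ on alternating sides, each attached to the next. Here $\ell\equiv n\pmod2$, and $\Lambda_p$ consists of rows exactly when $p\equiv n\pmod2$. The first vertex of $\Lambda_1$ has one further neighbour, the \textbf{sink}.

\paragraph{Four registers.} The \textbf{digit}, \textbf{degree}, \textbf{multiplier} and \textbf{program} registers have $W$, $D+1$, $K+1$ and $K+1$ pairs respectively. Degree pair $j$ is attached to $\pi_j$ in a new path with $D+2$ rows and $D+2$ columns. One column pair, the \textbf{collector}, is attached to each of the multiplier pairs $1,\dots,K$.

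\paragraph{Two trunks.} The first trunk is the chain for the variables of $9K$ new rows, followed by the forms of the digit and degree registers. For $0\le i\le9K$, let $R^{(i)}$ be its pair from which exactly $i$ of the new rows lie ahead. The second trunk is the chain for the forms of the multiplier and program registers. Let $R^*$ be its first pair.

The trunks have at most $16K$ cells in total. Take a path $P$ with $40K$ rows and $40K$ columns, and replace its first columns by these cells. The neighbours of a replaced column become the common neighbours of the cell. Thus, once all these cells are replaced by their centres, $P$ is a path again. Program pair $0$ is attached to $\pi_0$ in $P$. The other program pairs will be attached to $P$ in Lemma \ref{lem:unit}.

\paragraph{The probes.} Add a row $\omega$. A \textbf{probe} is a padded chain with a padded column pair, its \textbf{front}, attached to its first pair. The row $\omega$ is adjacent to exactly one vertex of each front. A probe carries a digit $0\le z<2^W$. Its \textbf{type} consists of a kind (light, heavy or full) and indices $p,i,j$. The forms of a light probe are
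\[
\zeta^{\rm dig}(z),\ \Delta(\Lambda_p),\ \zeta^{\rm dig}(z),\ \Delta_j^{\rm deg},\ \Delta(R^{(i)}).
\]
A heavy probe continues with $\Delta(R^*),\Delta_0^{\rm mul},\Delta_0^{\rm mul},\Delta_0^{\rm prog},\Delta_0^{\rm prog}$. A full probe is a heavy one with $i=9K$ and the last form omitted.

We use three families of types, each with all $0\le j\le D$. Below, $l$ runs over non-negative integers.
\begin{itemize}
\item \emph{Low:} full, with $p=\ell-2\lceil n^{0.9}\rceil-l\Gamma$ and $l\Gamma\le n/2$.
\item \emph{Dyadic:} light or heavy, with $i\in\{0,\Gamma,\dots,9K\}$. The row pair $\Lambda_p$ is chosen so that the number $m$ in Lemma \ref{lem:probe} is $2^{t-2}-D$ or $2^{t-2}-D-1$.
\item \emph{High:} light, with $i=0$, $p=p_1+l\Gamma$ and $l\Gamma\le2n/3$, where $\Lambda_{p_1}$ is the first row pair.
\end{itemize}
There are $O(n^{0.3})$ types. We take $\lceil n^{0.25}\rceil$ \textbf{groups}, each with $\lceil n^{0.13}\rceil$ probes of every type. One group is \textbf{active}. The row $\omega$ is adjacent to the first vertex of the front in this group, and to the second vertex in the other groups.

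\paragraph{The unit.} This is the chain for
\[
\partial_\omega,\ \Delta(\Lambda_\ell),\ \Delta_0^{\rm dig},\ \Delta_0^{\rm dig},\ \Delta_0^{\rm deg},\ \Delta_0^{\rm deg},\ \Delta(R^{(9K)}),\ \Delta(R^*),\ \sum_{i\ge1}\Delta_i^{\rm prog}.
\]
Its first pair is attached to the collector. Each of its cells has one new row as a common neighbour.

\paragraph{The adjusters.} These are described in Section \ref{sec:adjust}. They are padded, and have $O(h\log^3n)$ vertices, $O(n^{1.1})$ edges and maximum degree $O(n^{0.8})$. They meet the rest of $Q$ only in one row pair of the ladder, and a signal entering them from there dies.

\medskip
Outside the ladder, $G$ has $O(K)$ vertices. Choose $\ell=n-O(K)$, and add an isolated edge to $Q$ if necessary, so that $G$ has exactly $n$ rows. We will see below that it has $n-1$ columns.

The column $\kappa$ is joined to the following rows:
\begin{itemize}
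\item the sets given by Lemma \ref{lem:H} for some $Y',Y''\in\cY$, in $H'$ and $H''$;
\item one row of each multiplier pair $1,\dots,K$;
\item a set $S_1$ of rows of the ladder and the adjusters.
\end{itemize}
Let $S_Q$ be the set of all its neighbours in $Q$. By \eqref{eq:rec},
\begin{equation}\label{eq:G}
\rho_G=\rho_Qq^2+xq^2\sum_{v\in S_Q}\rho_{Q-v}+\rho_Q\,q\,\big(2q_1+\Psi(Y')+\Psi(Y'')\big).
\end{equation}
Put $Z(Y)\df\val\big(\rho_Q\,q\,\Psi(Y)\big)$. This is an integer that depends linearly on $Y$.

\subsection{The effect of the probes and the unit}
Once $\omega$ is deleted, the unit and all probes are idle. Indeed, the first form of the unit vanishes, and a signal reaching a front has nowhere to go. It follows that, in the absence of $\omega$:
\begin{itemize}
\item A signal $\Delta(\Lambda_p)$ dies in the upward direction. Going down, it deletes $\Lambda_1,\dots,\Lambda_p$ and the sink, and contributes $\pm x^p$.
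\item A signal $\Delta(R^{(i)})$ or $\Delta(R^*)$ obeys \eqref{eq:chain}. The branch going backwards along the trunk dies at its first pair.
\end{itemize}

\begin{lemma}\label{lem:probe}
Consider a probe of type $\tau$ with digit $z$. Moving the edge of $\omega$ from the second to the first vertex of its front increases $Z(Y)$ by $z\lambda_\tau(Y)$, where
\[
\lambda_\tau(Y)=\pm2^{c_\tau+j}L(f_\tau U_jY),\qquad f_\tau(s)=s^m\rho_{G_\tau}(-1/s).
\]
Here $f_\tau$ is a monic integer polynomial of degree $m$ that does not depend on any digits of probes or on $j$. There are $c_0=O(W)$ and $c_1=8K+O(1)$ such that
\[
\begin{array}{lll}
\text{light:}&c_\tau=c_0+i,&m=n-p-3i-O(W);\\
\text{heavy:}&c_\tau=c_0+c_1+i,&m=n-p-O(K);\\
\text{full:}&c_\tau=c_0+c_1+9K+O(1),&m=\ell-p+O(n^{0.89}).
\end{array}
\]
In each case, $m+p$ depends only on $n$, the kind and $i$.
\end{lemma}
\begin{proof}
The change in $\rho_Q$ is $x\br{\Delta}_{Q-\omega}$, where $\Delta$ is the form of the front. By \eqref{eq:chain}, this signal becomes the product of the forms of the probe. We then run the signals on the ladder and the trunks as above, and apply Lemma \ref{lem:reg}.

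The digit register is deleted and contributes $-2^Wz$. The degree register contributes $2^{D+j}\Delta_j^{\rm deg}$, with its other rows deleted. The pair rule turns this signal into $\pi_j$, since the other ports attached to the pair belong to idle chains. By \eqref{eq:path}, we obtain the factor $U_j$.

For a heavy probe, the multiplier and program registers are also deleted, and each contributes $-2^{K+1}$. For a full probe, the program register instead contributes $2^K\Delta_0^{\rm prog}$, which becomes $\pi_0$. In this case all cells of $P$ have been replaced by centres, so $P$ contributes only a power of $-x$.

Every edge of weight $1/2$ ends in a deleted row. Let $G_\tau$ be the remaining graph, without the paths evaluated by \eqref{eq:path}, together with $H^\circ$ and an instance of $H$ with $\rho_H=q$. It does not depend on the digits of probes, since the digit register is gone.

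Each cell that was passed gives a factor $2$. Together with $2^{c_H}$ and the factors above, this gives $c_\tau$. The total power of $x$ is $n-m$. For a full probe, only $O(n^{0.89})$ vertices survive apart from $\Lambda_{p+1},\dots,\Lambda_\ell$. This gives the values of $m$.
\end{proof}

\begin{lemma}\label{lem:unit}
The program pairs $1,\dots,K$ can be attached to $P$, using at most $n^{1.775}$ edges, so that the following holds. Moving the edge of $\kappa$ within multiplier pair $i\geq1$ changes $\val(\rho_G)$ by $\pm2^{i-1}u$. Here $u$ is a power of two that is independent of all digits, and
\[
\log_2u=c_0+c_1+9K-c_H+t+O(1).
\]
\end{lemma}
\begin{proof}
The change in $\rho_G$ is $\pm xq^2\br{\Delta_i^{\rm mul}}_Q$. The signal deletes pair $i$ and passes through the collector into the unit. Branches into the other multiplier pairs die, since only the collector distinguishes the two rows of such a pair. The unit deletes $\omega$, and we proceed as in Lemma \ref{lem:probe}. This time the whole ladder and all four registers are deleted, and all cells of $P$ are replaced by centres.

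Suppose program pair $l\geq 1$ is attached to a form $\beta_l$ on the columns of $P$. By Lemma \ref{lem:reg} and the pair rule, we are left with the signal $\sum_{l\geq1}2^{l-1}\beta_l$ on $P$. It is multiplied by a power of $x$ and by $\pm2^{c+i-1}$, where $c=c_0+c_1+9K-c_H+O(1)$.

Let $G_*$ be the remaining graph outside $P$, including $H'$ and $H''$. It consists of padded vertices with their pendant neighbours, three paths with an even number of vertices, and isolated edges. Hence it has a unique perfect matching, with $\nu=O(h\log^3n)$ edges. So $g(s)\df s^\nu\rho_{G_*}(-1/s)$ has the form $g_0+g_1s+\cdots$ with $g_0=\pm1$. The polynomial $g$ depends neither on the digits nor on the $\beta_l$.

Equally many rows and columns have been deleted, counting $\kappa$ and one column of $P$. Thus $G$ has $n-1$ columns, and the power of $x$ is $n-\nu-40K$. If $\sum_l2^{l-1}\beta_l=\sum_e\varphi_e\pi_e$, then by \eqref{eq:path} the change in value is
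\[
\pm2^{c+i-1}L(s\,g\,\varphi),\qquad\varphi\df\sum_e\varphi_eU_e.
\]

Put $\gamma=1-g_0g_1$ and $f=g^2(1+2\gamma s)$. Then
\[
f-f'/2=g\cdot\big[(g-g')(1+2\gamma s)-\gamma g\big].
\]
The bracket has zero constant term. Define $\varphi$ by setting it equal to $s\varphi$. By \eqref{eq:parts}, $L(sg\varphi)=2^t$.

The polynomial $\varphi$ has degree at most $\nu$, and the $\varphi_e$ are integers of size $n^{O(\nu)}$. So $\sum\varphi_e\pi_e$ is supported on $O(\nu)$ columns in the middle of $P$. Expanding its coefficients in binary gives the required forms $\beta_l$, of which $O(\nu\log n)\le K$ are non-zero. This uses $O(\nu^2\log n)$ edges, and $u=2^{c+t}$.
\end{proof}

The graph $G-\kappa$ now has at most $n^{1.78}$ edges and maximum degree $O(K)$. By \eqref{eq:G} and Lemma \ref{lem:unit},
\begin{equation}\label{eq:value}
\val(\rho_G)=V(S_1)+Z(Y')+Z(Y'')+cu.
\end{equation}
Here the edges of $\kappa$ to the multiplier pairs let us choose any integer $0\le c<2^K$, and $V(S_1)$ does not depend on $Y'$, $Y''$ or $c$. Put $N\df2^{-5h}M$. The theorem rests on two lemmas.

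\begin{lemma}[main]\label{lem:main}
The digits of the probes and the active group can be chosen so that, for some integer $z_0$, every integer $z\equiv z_0\pmod{2^h}$ with $|z-z_0|\le N$ has the form $Z(Y')+Z(Y'')+cu$ with $Y',Y''\in\cY$ and $0\le c<2^K$.
\end{lemma}

\begin{lemma}\label{lem:adjust}
Let $T$ be admissible with $|T|\le M\exp(-n^{4/5})$. Whatever the other choices, there is a set $S_1$ for which $\val(\rho_G)\equiv T\pmod{2^h}$ and $|\val(\rho_G)-T|\le N$.
\end{lemma}

To deduce Theorem \ref{thm:main}, make the choices of Lemma \ref{lem:main}, and take $Y',Y'',c$ representing $z_0$. Lemma \ref{lem:adjust} gives $S_1$ such that $z=T-V(S_1)$ satisfies the conditions of Lemma \ref{lem:main}. Keep $S_1$, and change $Y',Y'',c$ so that they represent $z$. By \eqref{eq:value}, we then have $\per(A_G)=2^{n-t}T$.

\subsection{Proof of the main lemma}
Let $\delta$ be a non-zero difference of two elements of $\cY$. Thus $\delta=\sum_{j<D}\delta_jU_j$ with integers $|\delta_j|<2^{k+D}$.

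\begin{claim}\label{cl:size}
Fix a type $\tau$ from one of the three families, except for its index $j$. Then
\[
\log_2\max_j|\lambda_\tau(\delta)|=c_\tau+\log_2(2^{-m}m!)+O(n^{0.86}).
\]
\end{claim}
\begin{proof}
For a low type, $m\ge n^{0.9}$, and $G_\tau$ has $O(m+n^{1.71})$ edges and maximum degree $O(n^{0.86})$. For the other types, $m\ge n/9$, and $G_\tau$ has $O(n^{1.78})$ edges and maximum degree $O(K)$. In all cases Lemma \ref{lem:size} applies with $S=m/100$ and $E/S=O(n^{0.81})$.

We have $|\delta(s)U_j(s)|\le2^{O(k)}(s+4)^{2D}$ for $s\geq0$. So the range $s\le S$ contributes at most $2^{-m}\cdot2^{-m}m!$ to each of the integrals $L(f_\tau U_j\delta)$ and $L(f_\tau\delta^2)$. For $s\ge S$ we have $e^{-O(n^{0.81})}s^m\le f_\tau(s)\le s^m$. This gives the upper bound.

For the lower bound, the leading coefficient of $\delta$ is a non-zero integer. By the extremal property of the Legendre polynomials, the integral of $\delta^2$ over any unit interval is at least $16^{-D}/(2D+1)$. Using the interval $[m/2,m/2+1]$, we get
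\[
\sum_j\delta_jL(f_\tau U_j\delta)=L(f_\tau\delta^2)\ge2^{-m}m!\,2^{-O(n^{0.86})}.\qedhere
\]
\end{proof}

Put $\eta\df2^{-W/2}$, and define the major arcs
\[
\fM\df\{\theta\in\mathbb R/\mathbb Z:\ \|2^h\theta\|\le2^{2h}/M\}.
\]
Their measure is $2^{2h+1}/M$.

\begin{claim}\label{cl:bohr}
If $\|\theta u\|\le2^{-2B}$ and $\|\theta\lambda_\tau(\delta)\|\le2\eta$ for all types $\tau$, then $\theta\in\fM$.
\end{claim}
\begin{proof}
Write $\theta=r+\varepsilon$ with $ru\in\mathbb Z$ and $|\varepsilon u|\le2^{-2B}$. Put $\Theta=2^{W/10}$. We make the following observation.

Let $\lambda_0,\lambda_1,\dots$ be among the values $\lambda_\tau(\delta)$. Suppose that $|\lambda_{l+1}|\le\Theta|\lambda_l|$, that each $r\lambda_l$ has denominator at most $\Theta$, and that $|\varepsilon\lambda_0|\le2\eta\Theta$. Then $|\varepsilon\lambda_l|\le2\eta$ for all $l$. Indeed, if $|\varepsilon\lambda_l|\le2\eta\Theta$, then $\|r\lambda_l\|\le2\eta+2\eta\Theta<1/\Theta$. So $r\lambda_l$ is an integer, and $|\varepsilon\lambda_l|=\|\theta\lambda_l\|\le2\eta$. The observation follows by induction.

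\emph{Low types.} For each $p$, take the value that is largest over $j$, and order these values by increasing $m$. By Claim \ref{cl:size}, consecutive ratios are at most $n^\Gamma2^{O(n^{0.86})}\le\Theta$. By Lemmas \ref{lem:adic}, \ref{lem:probe} and \ref{lem:unit}, all these values are multiples of $u$, since $c_H\ge k$. The first has $m=O(n^{0.9})$, so it is at most $2^Bu$ in absolute value. The observation therefore applies. The last value has $m\ge n/2$, and so
\[
|\varepsilon|\le2^{O(n)}/\lfloor n/2\rfloor!.
\]
In particular, $|\varepsilon\lambda_\tau(\delta)|\le2^{-n}$ for every type with $m\le0.4n$. This includes all dyadic types.

\emph{Dyadic types.} Write $\delta=2^v\delta^*$, where $\delta^*\in\mathbb Z[s]$ is non-zero modulo $2$. Then $v\le k+D$. Given the kind and $i$, our choice of $m$ allows us to pick $j\le D$ so that $f_\tau U_j\delta^*\bmod2$ has degree $2^{t-2}-1$. By Lemma \ref{lem:adic},
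\[
v_2(\lambda_\tau(\delta))=c_\tau+O(k).
\]
As $c_1\le9K$, the numbers $c_\tau$ run from $c_0$ to $c_0+c_1+9K\ge\log_2u$ with gaps at most $\Gamma$.

Let $2^w$ be the denominator of $r$, and suppose that $w>c_0+W/10$. Choose $c_\tau$ within $\Gamma$ of $w-W/20$. The resulting value $\lambda$ has $w-W/10\le v_2(\lambda)<w$, so $\|r\lambda\|\ge1/\Theta$. But $\|r\lambda\|\le2\eta+2^{-n}$, a contradiction. Hence $w\le c_0+W/10\le h$.

\emph{High types.} Again take the largest value for each $p$, ordered by increasing $m$. These values are multiples of $2^{c_0}$, so each $r\lambda_l$ has denominator at most $\Theta$. The first has $m\le0.4n$, so the observation applies. The last has $m=n-O(W)$. Hence $|\varepsilon|\le n^{O(W)}/M\le2^h/M$, and $\theta\in\fM$.
\end{proof}

Let $\mathcal B(\delta)$ be the set of $\theta$ with $\|\theta\lambda_\tau(\delta)\|\le\eta$ for all $\tau$. Split it into $2^{2B}$ parts according to the arc of length $2^{-2B}$ that contains $\theta u$. By Claim \ref{cl:bohr}, the difference of two points in the same part lies in $\fM$. Hence
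\begin{equation}\label{eq:measure}
|\mathcal B(\delta)|\le2^{2B+2h+1}/M.
\end{equation}

By Lemma \ref{lem:probe}, when a given group is active we have
\begin{equation}\label{eq:Z}
Z(Y)=Z_0(Y)+\sum_{\text{probes in the group}}z\,\lambda_\tau(Y).
\end{equation}
The linear functional $Z_0$ is what we would get with no group active. It depends on all the digits, but it is determined by $D$ integers of size $n^{O(n)}$. So it belongs to a fixed set $\mathcal Z$ of $n^{O(nD)}$ functionals.

For now, fix an \emph{arbitrary} $Z_0\in\mathcal Z$ and a group, and let \eqref{eq:Z} define $Z$. Choose all digits independently and uniformly. Put
\[
\psi(\theta)\df\frac1{|\cY|}\sum_{Y\in\cY}e(\theta Z(Y)),\qquad\phi(\theta)\df2^{-K}\sum_{0\le c<2^K}e(\theta cu).
\]
Expanding the square, $\mathbb E|\psi(\theta)|^2$ is at most the average, over $\delta=Y'-Y''$, of
\[
\prod_{\text{probes in the group}}\big|\mathbb E_z\,e(\theta z\lambda_\tau(\delta))\big|.
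\]
There are three cases.
\begin{itemize}
\item The terms with $\delta=0$ have total weight $1/|\cY|\le M^{-2}$.
\item If $\delta\neq0$ and $\theta\notin\mathcal B(\delta)$, then at least $n^{0.13}$ factors are at most $1/(2^{W+1}\eta)\le\eta$. So the product is at most $M^{-2}$.
\item If $\delta\ne0$ and $\theta\in\mathcal B(\delta)\setminus\fM$, then $\|\theta u\|>2^{-2B}$ by Claim \ref{cl:bohr}. So $|\phi(\theta)|\le2^{2B-K}$.
\end{itemize}
Together with \eqref{eq:measure}, this gives
\[
\mathbb E\int_{\theta\notin\fM}|\psi|^2|\phi|\,d\theta\le2M^{-2}+2^{4B+2h+1-K}/M\le2^{-K/2}/M.
\]

Call the group \emph{good for $Z_0$} if this integral is at most $1/(20M)$. By Markov's inequality, it fails to be good with probability at most $2^{-K/3}$. Different groups have independent digits, and
\[
|\mathcal Z|\cdot2^{-n^{0.25}K/3}\le2^{O(n^{1.16}\log n)-n^{1.17}/3}<1.
\]
So we can choose the digits in such a way that \emph{every} $Z_0\in\mathcal Z$ has a good group. This applies in particular to the functional $Z_0$ that these digits actually produce. Make a good group for it active.

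Let $\mu$ be the distribution of $Z(Y')+Z(Y'')+cu$ for independent uniform $Y',Y'',c$. Its Fourier transform is $\psi^2\phi$. By \eqref{eq:value}, it is supported on at most $2M+1$ integers, so $\mu(z_0)\ge1/(2M+1)$ for some $z_0$. Let $z\equiv z_0\pmod{2^h}$ and $|z-z_0|\le N$. Then $\|\theta(z-z_0)\|\le2^{-4h}$ on $\fM$, and Fourier inversion gives
\[
|\mu(z)-\mu(z_0)|\le2\pi\cdot2^{-4h}\cdot\frac{2^{2h+1}}M+\frac2{20M}<\frac1{2M+1}.
\]
Hence $\mu(z)>0$. This proves Lemma \ref{lem:main}. \qed

\section{The adjusters}\label{sec:adjust}
It remains to describe the adjusters and prove Lemma \ref{lem:adjust}. Write $G^\circ=G-\kappa$, and put
\[
I_d\df2^{t+1}\int_{n/100}^\infty s^{n-d}\rho_{G^\circ}(-1/s)e^{-2s}\,ds\qquad(0\le d\le3h).
\]
By Lemma \ref{lem:size}, the factor $\rho_{G^\circ}(-1/s)$ lies between $\exp(-O(n^{0.78}))$ and $1$. The integral is therefore concentrated at $s=(1/2+o(1))n$, and
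\[
M\exp(-O(n^{0.78}))\le I_0\le M,\qquad I_{d+1}=(2+o(1))I_d/n.
\]
Let $G'$ arise from $G^\circ$ by deleting vertices of total degree $o(n)$, and possibly replacing one cell by its centre. If $d+\deg\rho_{G'}\le n$, the same lemma gives
\begin{equation}\label{eq:Id}
\val(x^d\rho_{G'})=(-1)^d(1+o(1))I_d.
\end{equation}

A \textbf{switch} is a form $\alpha$ on rows, where $\kappa$ is joined either to the rows with coefficient $+1$ or to those with coefficient $-1$. Flipping it changes $\val(\rho_G)$ by $\pm\val(x\br\alpha_{G^\circ})$. The absolute value of this change is the \textbf{size} of the switch. By \eqref{eq:rec}, the changes caused by different switches add up.

\paragraph{Fine switches.} Let $N_*$ be the largest power of two not exceeding $n^{0.8}$, and let $N_0,N_1,N_2$ range over the powers of two in $[2,N_*]$. We add the following padded components. The sizes, up to factors $1+o(1)$, follow from Lemma \ref{lem:rules} and \eqref{eq:Id}.
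\begin{enumerate}
\item Take $\lceil n^{0.3}\rceil$ row pairs whose first rows are all joined to the same $N_*$ columns. Each pair is a switch of size $N_*I_2$.
\item For each $(N_1,N_2)$, take two row cells. In each, two ports are attached to the sums of the variables of $N_1$ and $N_2$ new columns. The third port is a switch of size $2N_1N_2I_3$.
\item For each $(N_0,N_1,N_2)$, take two sequences of row pairs $R_0,\dots,R_h$, joined consecutively by links of multiplicities $N_1,N_2,1,\dots,1$. The first row of $R_0$ has $N_0$ further neighbours. The pairs $R_0$, $R_1$ and $R_i$ $(i\ge2)$ are switches of sizes $N_0I_2$, $N_0N_1I_4$ and $N_0N_1N_2I_{2i+2}$. Signals moving away from $R_0$ die.
\end{enumerate}
All these sizes are even integers; in the second case, use Lemma \ref{lem:rules}(c). Their sum exceeds $n^{0.09}I_1$.

Since $N_*^2\ge n^{1.5}$ and $N_*^3\ge n^{2.3}$, the ranges of sizes listed in items 2 and 3 overlap. Thus, for every $y$ between $I_{2h}$ and the largest size, at least two switches have sizes in $[y/3,y)$.

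It follows that every number in $[0,10I_1]$ is within $I_{2h}$ of a sum of sizes of distinct fine switches. Go through the switches in decreasing order of size, and take each one that does not overshoot. Let $y$ be the size of the last one skipped. At that moment the remainder is less than $y$. All smaller switches are then taken, and their sizes add up to at least $y-I_{2h}$.

\paragraph{Dyadic switches.} Define trees of row pairs recursively. The tree $\mathcal T_0$ is a single pair. In $\mathcal T_{r+1}$, the root is joined to the roots of two copies of $\mathcal T_r$, each by a sequence of $2^r$ links. The multiplicities are all $1$ in one sequence and all $2$ in the other.

Take $r=\log_2h$. The tree has $O(h\log h)$ vertices and $h$ leaves, each $h-1$ links from the root. The products of the multiplicities along these routes are $2^i$, $0\le i<h$. Identify the root with the row pair $\Lambda_p$, where $p=n-2^{t-1}+2-2h$, and pad the rest of the tree. Any signal moving towards the leaves dies.

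The leaves are switches. For leaf $i$, we have
\[
x\br{\Delta}_{G^\circ}=\pm2^ix^{2h-1}\br{\Delta(\Lambda_p)}_{G'},
\]
where $G'$ is $G^\circ$ with the route from the leaf deleted, except for the root. By \eqref{eq:Id}, the size of this switch is at most $3\cdot2^iI_{2h-1}$.

Now $\omega$ is present, so signals leaving the ladder for a probe or the unit need not die. However, they contribute multiples of $4$. Such a signal enters the second cell of a chain, and the cell rule gives $2x^2\Delta(R_2)\Delta(R_3)$. The edges of weight $1/2$ may be dropped, because $(\partial_a-\partial_b)(\partial_a+\partial_b)=0$. The signal $\Delta(R_2)$ then enters the first cell, and Lemma \ref{lem:rules}(c) gives another factor $2$. Hence, for a subgraph $G''$ and some $\Phi\in\mathbb Z[x]$,
\begin{equation}\label{eq:mod4}
\br{\Delta(\Lambda_p)}_{G'}=\pm x^p\rho_{G''}+4\Phi.
\end{equation}
Since $n-(2h-1+p)=2^{t-1}-1$, Lemma \ref{lem:adic} shows that the size of switch $i$ has valuation exactly $i+1$.

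\paragraph{The parity switch.} Let $j=n-(2^t-1)$. If $j=0$, then $\val(\rho_G)$ and $T$ are both odd, and no parity switch is needed. If $j=1$, use $\partial_v$ for a row $v$ of the ladder. If $j\ge2$, use the row pair $\Lambda_{j-1}$, for which \eqref{eq:mod4} holds in $G^\circ$ with $p=j-1$. In both cases $x\br\alpha$ is congruent modulo $2$ to $x^j$ times a matching polynomial. So the size of the switch is odd by Lemma \ref{lem:adic}. It is at most $3I_1$ by \eqref{eq:Id}.

\begin{proof}[Proof of Lemma \ref{lem:adjust}]
Put each fine switch in the position that gives the smaller value. Set the other switches arbitrarily, and let $\kappa$ have no further neighbours in the ladder. Then $\kappa$ has $o(n)$ neighbours, so $\val(\rho_G)=(1+o(1))I_0$ by \eqref{eq:rec} and \eqref{eq:Id}.

There are $(1-o(1))n$ rows of the ladder outside the parity switch. Joining $\kappa$ to one of them lowers the value by $(1+o(1))I_1=(2+o(1))I_0/n$. Since $|T|\le I_0/2$, we can add such edges until
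\[
5I_1\le T-\val(\rho_G)\le7I_1.
\]
Flip the parity switch if necessary, so that this difference is even. It now lies in $[0,10I_1]$. The fine switches bring it below $I_{2h}$ in absolute value, and keep it even.

Finally, the dyadic switches $0,\dots,h-2$ have valuations $1,\dots,h-1$. Using them in this order, we make the difference divisible by $2^h$. Its absolute value is then at most
\[
I_{2h}+3\cdot2^hI_{2h-1}\le2^{h+2}(3/n)^{2h-1}M\le N.\qedhere
\]
\end{proof}

This completes the proof of Theorems \ref{thm:main} and \ref{thm:krauter}.

\section{Open Questions}
Our construction needs $n$ to be very large, and a more economical one would be of interest.

\begin{problem}
Prove Kr\"auter's conjecture for the finitely many $n>20$ not covered by Theorem \ref{thm:krauter}.
\end{problem}

The loss $\exp(-n^{4/5})$ in Theorem \ref{thm:main} comes from the number of $-1$ entries in our matrices. Some loss is unavoidable, since the largest two values of the permanent are $n!$ and $n!-2(n-1)!$.

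\begin{problem}
Is there a constant $c>0$ such that, for all large $n$, every number $2^{n-t}T$ with $T$ admissible and $|2^{n-t}T|\le c\cdot n!$ is the permanent of a matrix in $\Omega_n$?
\end{problem}

Ingram and Razborov \cite[Problem 4]{IR} asked whether every value of the permanent is attained by a matrix with all its $-1$ entries on or above the diagonal. Theorem \ref{thm:main} suggests a concrete first step.

\begin{problem}
Does Theorem \ref{thm:main} remain true for such ``upper triangular'' matrices?
\end{problem}

\begin{thebibliography}{99}
\bibitem{BG} M. V. Budrevich and A. E. Guterman, Kr\"auter conjecture on permanents is true, \emph{J. Combin. Theory Ser. A} 162 (2019), 306--343.
\bibitem{CFI} J.-Y. Cai, M. F\"urer and N. Immerman, An optimal lower bound on the number of variables for graph identification, \emph{Combinatorica} 12 (1992), 389--410.
\bibitem{CX} R. Curticapean and M. Xia, Parameterizing the permanent: genus, apices, minors, evaluation mod $2^k$, arXiv:1511.02321.
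\bibitem{DW} A. Dawar and G. Wilsenach, Lower bounds for symmetric circuits for the determinant, arXiv:2107.10986.
\bibitem{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972), 190--232.
\bibitem{HKS} Z. Hunter, M. Kwan and L. Sauermann, Exponential anticoncentration of the permanent, arXiv:2509.22577.
\bibitem{IR} D. Ingram and A. Razborov, On the range of the permanent of $(\pm1)$-matrices, \emph{Linear Algebra Appl.} 743 (2026), 271--285. Problem numbers refer to arXiv:2507.09433.
\bibitem{KS} A. R. Kr\"auter and N. Seifter, On some questions concerning permanents of $(1,-1)$-matrices, \emph{Israel J. Math.} 45 (1983), 53--62.
\bibitem{Minc} H. Minc, Theory of permanents 1982--1985, \emph{Linear Multilinear Algebra} 21 (1987), 109--148.
\bibitem{TV} T. Tao and V. Vu, On the permanent of random Bernoulli matrices, \emph{Adv. Math.} 220 (2009), 657--669.
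\bibitem{Wang} E. T. H. Wang, On permanents of $(1,-1)$-matrices, \emph{Israel J. Math.} 18 (1974), 353--361.
\bibitem{Wanless} I. M. Wanless, Permanents of matrices of signed ones, \emph{Linear Multilinear Algebra} 53 (2005), 427--433.
\end{thebibliography}
\end{document}
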